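\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hK}{\widehat K}

\begin{document}

\title{The critical temperature for random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In Gromov's temperature model, each reduced word $w$ in $m\ge2$ generators is made a relator, independently, with probability $(2m-1)^{(d-1)|w|}$. For $d\ge0$ the presentation is infinite, and the local-to-global principles used for relators of a single length do not apply.

We locate the phase transition of this model, settling a problem from Ollivier's 2005 list. The group is almost surely trivial if $d\ge1/2$, and it is infinite with positive probability if $d<1/2$. In the absence of short relators we obtain an asymptotically optimal isoperimetric inequality and cogrowth exponent.

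The proof resembles the unfolding and refolding of witnesses, recently introduced in graph bootstrap percolation, with van Kampen diagrams as the witnesses. Description length takes the place of edge density. The same tools show that in the usual density model, with relators of length $\ell$, the transition occurs at density $1/2-\Theta(\log\ell/\ell)$.
\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gro87,Gro93} introduced random groups in order to ask what a typical group looks like. Fix $m\ge2$ generators and put $q=2m-1$, so that there are about $q^\ell$ reduced words of length $\ell$. In the \emph{density model}, the relators are $q^{d\ell}$ independent, uniformly random reduced words of length $\ell$. The founding theorem of the subject \cite{Gro93,Oll04} says that, with high probability as $\ell\to\infty$, the group is infinite and hyperbolic if $d<1/2$, and has order at most two if $d>1/2$.

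This model singles out one length, and its conclusions are asymptotic in that length. The \emph{temperature model}, proposed by Gromov \cite{Gro00} and discussed by Ollivier \cite[\S IV.k]{Oll05}, uses all lengths at once. It defines a single random group, in which $1-d$ acts as an inverse temperature.

\begin{definition}
Let $0\le d\le1$. The group $G(m,d)$ has $m$ generators, and each nonempty reduced word $w$ is a relator, independently, with probability $q^{(d-1)|w|}$.
\end{definition}

There are about $q^{d\ell}$ relators of each length $\ell$, so one expects a transition at $d=1/2$ again. It is easy to see that the group collapses above this point. The difficulty is to show that it can survive below it. Long relators contain short ones as subwords, and the known local-to-global principles for isoperimetric inequalities deteriorate with the ratio of the longest relator to the shortest.

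\subsection{Main results}

Our first result settles the problem of the phase transition, recorded in \cite[\S IV.k]{Oll05}.

\begin{thm}\label{T_main}
If $d\ge1/2$, then $G(m,d)$ is almost surely trivial. If $d<1/2$, then $G(m,d)$ is infinite with positive probability.
\end{thm}

The probability is never $1$, since the generators themselves may be relators. In fact, short relators are the only obstacle. For a van Kampen diagram $D$ (see Section~\ref{S_diagrams}), let $|\partial D|$ be its boundary length and let $\|D\|$ be the sum of the perimeters of its inner faces.

\begin{thm}\label{T_iso}
For every $0\le d<1/2$ and $\eps>0$ there is a $k_0$ with the following property. Let $R$ be a random set of cyclically reduced words of length greater than $k_0$. Suppose that the events $\{r\in R\}$ are independent and that $\P(r\in R)\le q^{(d-1)|r|}$. Let $G$ be the group with relators $R$. Then, with probability at least $1-\eps$:
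\begin{enumerate}[nosep,label=(\alph*)]
\item every reduced diagram $D$ over $R$ satisfies
\[
|\partial D|\ge(1-2d-\eps)\|D\|;
\]
\item for every $n\ge k_0$, at most $q^{(1/2+\eps)n}$ cyclically reduced words of length $n$ are trivial in $G$.
\end{enumerate}
\end{thm}

The constants $1-2d$ and $1/2$ are the optimal ones already for relators of a single length \cite{Oll07,OllCo}. Since only an upper bound on $\P(r\in R)$ is assumed, the set of lengths is arbitrary.

\begin{corollary}\label{C_group}
Suppose that $\eps<1/2-d$ and that (a) and (b) hold. Then $G$ is torsion-free and non-amenable, its presentation complex is aspherical, and it is a direct limit of hyperbolic groups. If $R$ is infinite, then $G$ is not finitely presentable.
\end{corollary}

Our method also applies to the density model at the critical density \cite[\S IV.a]{Oll05}. All logarithms below are in base $q$. Write $d=1/2-f$. Duchin, Jankiewicz, Kilmer, Leli\`evre, Mackay and S\'anchez \cite{DJKLMS} proved that, with high probability, the group is infinite and hyperbolic if $f\ge10^5(\log\ell/\ell)^{1/3}$. Refining an argument of Kozma, they also showed that it has order at most two if $f\le(\log\ell)/(4\ell)-(\log\log\ell)/\ell$. We close this gap up to a constant factor.

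\begin{thm}\label{T_half}
There is a constant $C=C(m)$ such that, if $f\ge C\log\ell/\ell$, then the random group at density $1/2-f$ is infinite, torsion-free and hyperbolic with high probability.
\end{thm}

\subsection{Outline}

We recall diagrams in Section~\ref{S_diagrams} and describe the proof in Section~\ref{S_approach}. Earlier work is discussed in Section~\ref{S_earlier}, and Section~\ref{S_Qs} lists some open problems. The case $d\ge1/2$ of Theorem~\ref{T_main} is proved in Section~\ref{S_collapse}. Section~\ref{S_survival} contains the proofs of Theorem~\ref{T_iso}, its corollary, and the case $d<1/2$. We prove Theorem~\ref{T_half} in Section~\ref{S_half}.

\subsection{Diagrams as witnesses}\label{S_diagrams}

Let $R$ be a set of nonempty cyclically reduced words. A \emph{diagram} over $R$ is a finite connected graph embedded in the sphere, whose edges are oriented and labelled by generators. Each face has a starting corner and a direction, so that its boundary walk spells a word. At most one face is \emph{outer}. The other faces are \emph{inner}; there is at least one, and each spells an element of $R$. We write $|\partial D|$ for the length of the outer word. If there is no outer face, then $D$ is \emph{spherical} and $|\partial D|=0$.

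Every edge has two \emph{sides}, each belonging to a face. The $i$th side of an inner face spelling $r$ has \emph{address} $(r,i)$, and the $i$th side of the outer face has address $(*,i)$. The diagram is \emph{reduced} if no edge has the same address on both sides. We use three standard facts.
\begin{itemize}[nosep]
\item A nonempty cyclically reduced word is trivial in the group if and only if it is the outer word of a reduced diagram \cite[Chapter~V]{LS}. Thus diagrams are witnesses of triviality.
\item If there is no reduced spherical diagram, then the presentation complex is aspherical \cite{Ger87}, and so the group is torsion-free.
\item If $R$ is finite and reduced diagrams have $O(|\partial D|)$ faces, then the group is hyperbolic \cite{Gro87}.
\end{itemize}
Relators are cyclically reduced, so a vertex of degree one can only lie in the outer face. Deleting it decreases $|\partial D|$ and leaves the inner faces unchanged. We therefore assume throughout that diagrams have no such vertices.

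\subsection{Our approach}\label{S_approach}

The plan has a parallel in the work of Kolesnik, Makai, Nenadov, P\'erez-Gim\'enez, Pra{\l}at and Zhukovskii \cite{KMNPPZ} on graph bootstrap percolation. They have no control over the size of their witnesses. They unfold a witness into small pieces, among which one edge may have many copies, and fold the pieces back into the random graph. For their lower bound they estimate the probability of the dense part of a witness only, and they follow this part across scales that grow by a bounded factor. We use this picture of a witness, but none of the theorems of \cite{KMNPPZ}.

A diagram is an unfolded witness, since one relator may occur in it many times. Its \emph{layers}, which play the role of dense parts, are the sets of relators that occur at least $t$ times, for $t\ge1$. Randomness is used only to say that a set of distinct relators has no short description. We show that a diagram with a short boundary would give such a description of a layer.

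A direct description is too expensive. Specifying where each short face is attached to a very long one can cost more than the attachment saves. Instead we descend through the scales, halving the length each time. At each step we chop the long faces into blocks, cut the diagram into small patches, and describe the blocks of each patch using the shorter relators as a dictionary. Different patches contain copies of the same blocks. The main step, Lemma~\ref{L_refold}, refolds their descriptions into descriptions of the layers. The loss at scale $k$ is $O(k^{-1/2})$ per letter. These losses are summable, so the number of scales does not matter.

\subsection{Relators of comparable lengths}\label{S_earlier}

The closest earlier work is Ollivier's. In the density model he proved the inequality in Theorem~\ref{T_iso}(a) \cite{Oll07} and the cogrowth bound in (b) \cite{OllCo}. His proof of the inequality orders the relators of a bounded diagram by multiplicity and shows that some initial segment is improbable. A local-to-global principle then handles large diagrams. His results on random quotients of hyperbolic groups \cite{Oll04} allow further relators to be added, provided that they are long enough in terms of the earlier ones. For a fixed number of relators with arbitrary lengths, see Ol'shanskii \cite{Ols92}. We know of no earlier proof that covers relators of all lengths at densities up to $1/2$.

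Lemma~\ref{L_copy} below is a coding version of Ollivier's multiplicity argument. Lemma~\ref{L_refold} is an approximate form of the convexity of the Lov\'asz extension of a submodular function \cite{Lov83}. That description length obeys the same linear inequalities as entropy, up to logarithmic errors, is shown in \cite{HRSV}. Kapovich and Schupp \cite{KS05} used Kolmogorov complexity to study generic one-relator groups, and separator arguments appear in Papasoglu's work on isoperimetric inequalities \cite{Pap09}.

\subsection{Questions}\label{S_Qs}

Theorem~\ref{T_half} determines the critical number of relators only up to a polynomial factor.

\begin{question}
Is there an $\alpha$ such that the transition in the density model occurs at $q^{\ell/2}\ell^{-\alpha+o(1)}$ relators?
\end{question}

Our proof of Theorem~\ref{T_main} conditions on the absence of all relators below a length that depends on $d$.

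\begin{question}
How does the probability that $G(m,d)$ is infinite behave as $d\uparrow1/2$?
\end{question}

\section{Collapse when $d\ge1/2$}\label{S_collapse}

\begin{proof}[Proof of Theorem~\ref{T_main} for $d\ge1/2$]
Let $a,b$ be distinct letters (generators or their inverses). For $n\ge1$ there are at least $q^{n-1}$ words $u$ of length $n$ such that $ua$ and $ub$ are reduced. For each such $u$, both words are relators with probability at least $q^{-(n+1)}$. These events are independent and their probabilities have infinite sum. Hence, almost surely, $a=b$ in $G(m,d)$.

Almost surely, then, all letters represent one element $g$, and $g^2=1$. There is also almost surely a relator of odd length, so $g=1$.
\end{proof}

\section{Survival when $d<1/2$}\label{S_survival}

Sections~\ref{S_K}--\ref{S_copy} are deterministic, and the implicit constants in them depend only on $m$.

\subsection{Description length}\label{S_K}

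Let $K(x\mid z)$ be the prefix Kolmogorov complexity of a finite object $x$ given a finite object $z$, divided by $\log_2q$. We use the following standard properties \cite{LV}. The implicit constants do not depend on $z$.

\begin{enumerate}[label=(K\arabic*)]
\item \emph{Kraft's inequality.} We have $\sum_xq^{-K(x\mid z)}\le1$.
\item \emph{Coding theorem.} If $\nu(x\mid z)\ge0$ is a fixed lower semicomputable function, then $K(x\mid z)\le-\log\nu(x\mid z)+O(1)$ for all $x$, and for all $z$ such that $\sum_x\nu(x\mid z)\le1$.
\item \emph{Submodularity.} If $x,y,u$ are encoded by strings of length at most $n$, where $n\ge2$, then
\[
K(x,y,u\mid z)+K(u\mid z)\le K(x,u\mid z)+K(y,u\mid z)+O(\log n).
\]
This is a consequence of the symmetry of information.
\item \emph{Rearrangement.} Let $x$ be a list of $n$ words, where $1\le n\le k^5$ and $k\ge2$. If $x'$ is obtained by permuting, concatenating and regrouping the entries of $x$, then $K(x'\mid z)\le K(x\mid z)+O(n\log k)$. Indeed, the instructions take $O(n\log k)$ bits. The same bound holds for undoing a permutation or a regrouping.
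\end{enumerate}

\subsection{Cells and layers}

Fix a reduced diagram $D$ with $N$ inner faces, and let $k\ge4$.

\begin{definition}
A \emph{division of size $k$} splits the sequence of sides of each face into intervals of length at most $k$, called \emph{cells}. Faces that spell the same relator must be split in the same way. The \emph{type} of a cell is its set of addresses. The \emph{word} of a type is the corresponding subword of the relator, or of the outer word.
\end{definition}

Distinct types are disjoint. For a set $Q$ of cells, we write $\#Q$ for the number of cells and $|Q|$ for their total length. We let $E(Q)$ be the number of edges with at least one side in $Q$.

Cut the graph $D$ at every vertex of degree at least three, and at every vertex where a cell starts. The resulting paths are the \emph{arcs} of the division. Each side of an arc is an interval in a single cell. Let $a(Q)$ be the number of arcs with both sides in $Q$. If $Q$ consists of all the cells of some set of faces, then
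\begin{equation}\label{E_arcs}
a(Q)\le3N+\#Q.
\end{equation}
To see this, suppress the vertices of degree two. Unless $D$ is a cycle, Euler's formula shows that at most $3N$ edges remain. Each cell of $Q$ then accounts for at most one further arc.

\begin{definition}
The \emph{multiplicity} of a type in $Q$ is the number of cells in $Q$ of that type. For $t\ge1$, the \emph{layer} $Y_t(Q)$ is the set of types of multiplicity at least $t$. For a nonempty set $Y$ of types, let $K(Y\mid z)$ be the complexity of the list of their words, taken in a fixed order of all types. We set $K(\emptyset\mid z)=0$ and
\[
\hK(Q\mid z)=\sum_{t\ge1}K(Y_t(Q)\mid z).
\]
\end{definition}

Note that $\sum_t\#Y_t(Q)=\#Q$.

\subsection{Cutting and refolding}

The first lemma breaks a set of cells into small parts.

\begin{lemma}\label{L_cut}
In a division of size $k$, any set $Q$ of cells can be partitioned into sets $Q_1,\dots,Q_s$, each of at most $k^3$ cells, such that
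\[
\sum_iE(Q_i)\le E(Q)+O(k^{-1/2}\#Q).
\]
\end{lemma}

\begin{proof}
Join two cells of $Q$ if they contain the two sides of an edge. This graph is planar, since we can split each face into sectors, one for each of its cells, and pass to the dual.

Lipton and Tarjan \cite[Theorem 2]{LT80} showed that, for any $J\ge1$, one can delete $O(n/\sqrt J)$ vertices from an $n$-vertex planar graph so that all remaining components have at most $J$ vertices. Apply this with $J=k^3$. As parts, take the components and the individual deleted cells. An edge is counted twice in $\sum_iE(Q_i)$ only if one of its sides lies in a deleted cell. There are $O(k\cdot k^{-3/2}\#Q)$ such edges.
\end{proof}

The next lemma puts the parts back together. The error is small per cell, however the types are shared among the parts.

\begin{lemma}\label{L_refold}
In a division of size $k$, let $Q$ be a set of at most $k^5$ cells, partitioned into $Q_1,\dots,Q_s$. Then, for all $z$,
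\[
\hK(Q\mid z)\le\sum_i\hK(Q_i\mid z)+O(\#Q\log^3k).
\]
\end{lemma}

\begin{proof}
We omit $z$ from the notation. Let $A,B$ be sets of types that occur in $Q$. Apply (K3) to the lists of words of $A\setminus B$, $B\setminus A$ and $A\cap B$. These have total length $k^{O(1)}$. Using (K4) to rearrange, we obtain
\begin{equation}\label{E_uncross}
K(A\cup B)+K(A\cap B)\le K(A)+K(B)+O\big((\#A+\#B)\log k\big).
\end{equation}
This is trivially true if $A$ or $B$ is empty.

Let $A_1,\dots,A_n$ be all the nonempty layers of all the parts $Q_i$, listed with repetition. Then $n\le\sum_j\#A_j=\#Q$. The number of sets $A_j$ that contain a given type is its multiplicity in $Q$.

By Batcher \cite{Bat68}, there is a sorting network on $n$ wires with $O(\log^2k)$ rounds. In each round, disjoint pairs of wires exchange their contents $(x,y)$ for $(\max\{x,y\},\min\{x,y\})$, and at the end any input is in non-increasing order. Place $A_j$ on wire $j$, and let each comparison replace $(A,B)$ by $(A\cup B,A\cap B)$. For each type, this runs the network on its indicator vector. Hence wire $t$ holds $Y_t(Q)$ at the end.

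The sum of the sizes of the sets on the wires is always $\#Q$. By \eqref{E_uncross}, the sum of their complexities increases by $O(\#Q\log k)$ in each round. This sum starts at $\sum_i\hK(Q_i)$ and ends at $\hK(Q)$.
\end{proof}

\subsection{Copying letters}\label{S_copy}

A small set of cells can be described directly. This is the only place where we use that $D$ is reduced.

\begin{lemma}\label{L_copy}
In a division of size $k$, let $Q$ be a set of at most $k^3$ cells. Then, for all $z$,
\[
\hK(Q\mid z)\le E(Q)+O\big((\#Q+a(Q))\log k\big).
\]
\end{lemma}

\begin{proof}
Order the types in $Q$ by non-increasing multiplicity, so that every layer is an initial segment. Order addresses first by type and then by position. Call a side in $Q$ \emph{copied} if the opposite side lies in $Q$ and has an earlier address. Otherwise call it \emph{free}. The two sides of an edge have different addresses, so each edge with a side in $Q$ has exactly one free side in $Q$.

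For a cell $c\in Q$, let $\phi(c)$ be its number of free sides. Let $\alpha(c)$ be the number of sides of arcs that lie in $c$ and are opposite a cell of $Q$. Then
\begin{equation}\label{E_sums}
\sum_{c\in Q}\phi(c)=E(Q),\qquad\sum_{c\in Q}\alpha(c)=2a(Q).
\end{equation}

Choose one cell of each type in a nonempty layer $Y$. We describe the words of $Y$ as follows. A header gives the number of types and, for each chosen cell, its length and its place in the fixed order on $Y$. It also lists the arcs along that cell whose opposite side is in $Q$ and whose opposite type is not later. For each such arc it gives the interval in the cell, the opposite type, the first opposite position, and the relative direction. The opposite type belongs to $Y$, since $Y$ is an initial segment. The header takes $O((1+\alpha(c))\log k)$ bits for each chosen cell $c$, and it determines which sides are copied.

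Now reconstruct the letters in the order of their addresses. The letter on a copied side is a known letter or its inverse, as specified by the direction. The words are reduced, so a letter on a free side has at most $q$ possible values, or $2m$ if it begins its word. The header determines the number of these choices, and we record them as a single integer. Therefore, for a suitable constant $C_1$,
\[
K(Y\mid z)\le\sum_{\text{chosen }c}\psi(c),\qquad\text{where }\psi(c)=\phi(c)+C_1(1+\alpha(c))\log k.
\]

For each type, choose a cell that minimizes $\psi$. A type of multiplicity $\mu$ belongs to exactly $\mu$ layers. Summing over the layers gives $\hK(Q\mid z)\le\sum_{c\in Q}\psi(c)$, and the lemma follows from \eqref{E_sums}.
\end{proof}

\subsection{Random relators}

We now turn to the setting of Theorem~\ref{T_iso}. By increasing $d$ slightly and decreasing $\eps$, we may assume that $d$ is rational. Put
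\[
\theta=1-d,\qquad\eta=\theta-1/2\in(0,1/2].
\]
Implicit constants may now depend on $m$ and $d$, but not on $k_0$. Let $k_0$ be a large power of two. The \emph{levels} are $k_0,2k_0,4k_0,\dots$. For each level $k$, let $z_k$ encode $k$ and the set of relators of length at most $k$. For a list $I$ of words, write $|I|$ for their total length.

The next lemma is our only use of randomness. It says that knowing the relators at one more level shortens descriptions by the expected amount.

\begin{lemma}\label{L_random}
With probability at least $1-1/k_0$, the following holds for every level $k\ge2k_0$. For every list $I$ of distinct relators with lengths in $(k/2,k]$, and every list $y$ of words,
\begin{equation}\label{E_random}
K(y\mid z_k)+\theta|I|\le K(I,y\mid z_{k/2})+O(\log k).
\end{equation}
Either list may be empty.
\end{lemma}

\begin{proof}
Fix $k$, and define
\[
\nu(y\mid z_k)=\frac1k\sum_Iq^{\theta|I|-K(I,y\mid z_{k/2})},
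\]
where $I$ ranges over lists of distinct relators with lengths in $(k/2,k]$. Since $z_k$ determines $k$, $z_{k/2}$ and these relators, $\nu$ is a lower semicomputable function that depends only on $m$ and $\theta$.

Condition on $z_{k/2}$. A given list $I$ of distinct words with lengths in $(k/2,k]$ is contained in $R$ with probability at most $q^{-\theta|I|}$. By (K1), the conditional expectation of $\sum_y\nu(y\mid z_k)$ is at most $1/k$. Hence this sum is at most $1$ with probability at least $1-1/k$.

In that case (K2) gives $K(y\mid z_k)\le-\log\nu(y\mid z_k)+O(1)$. Keeping a single term of $\nu$ yields \eqref{E_random}. Finally, the sum of $1/k$ over the levels $k\ge2k_0$ is $1/k_0$.
\end{proof}

For the rest of the proof of Theorem~\ref{T_iso}, we fix a set $R$ for which the conclusion of Lemma~\ref{L_random} holds.

\subsection{Induction over the levels}

Let $D$ be a reduced diagram over $R$. We define a division of size $k$ for each level $k$. A face of length at most $k$ is a single cell at level $k$. To pass from level $k$ to level $k/2$, split each cell of length greater than $k/2$ into two halves, with the first half of length rounded down. These divisions are nested. A face of length greater than $k$ has cells of length between $k/2$ and $k$ at level $k$.

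\begin{definition}
A cell is \emph{whole} if it is an entire inner face, and otherwise it is a \emph{block}. For a set $P$ of cells, let $B(P)$ be its set of blocks, and let $\|P\|$ be the total length of its whole cells. A \emph{patch of level $k$} is a set of at most $k^3$ cells of level $k$, in which every block has length at least $\eta k/2$.
\end{definition}

The condition on lengths is automatic, except for a short outer face. Let $a_0(P)$ be the number of arcs of the level $k_0$ division that have both sides in $P$.

\begin{prop}\label{P_main}
There are numbers $\lambda=O(\log k_0)$ and $\eps_k=O(k_0^{-1/2})$, independent of $D$, such that every patch $P$ of level $k$ satisfies
\begin{equation}\label{E_main}
\hK(B(P)\mid z_k)+\theta\|P\|\le E(P)+\lambda a_0(P)+\eps_k|P|.
\end{equation}
\end{prop}

\begin{proof}
At level $k_0$ there are no whole cells, since all relators are longer than $k_0$. Also $\#P\le2|P|/(\eta k_0)$. Thus Lemma~\ref{L_copy} gives \eqref{E_main}, with $\lambda=O(\log k_0)$ and $\eps_{k_0}=O(\log k_0/k_0)$.

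Let $k\ge2k_0$ and $h=k/2$, and suppose that \eqref{E_main} holds at level $h$. Let $P$ be a patch of level $k$, and let $P'$ be the set of cells of level $h$ into which $P$ is split. Passing from $P$ to $P'$ does not change $|P|$, $E(P)$ or $a_0(P)$. We have $\#P'\le2k^3\le h^5$. Every block of $P'$ has length at least $\eta h/2$, so
\begin{equation}\label{E_blocks}
\#B(P')=O(|P|/k).
\end{equation}

\emph{Step 1: remove one level from the dictionary.} Let $T$ be the set of whole cells of $P$ of length greater than $h$. These are the cells that turn into blocks, so $\|P\|=\|P'\|+|T|$. Let $I_t$ list the relators that are spelled by at least $t$ faces in $T$. Then $\sum_t|I_t|=|T|$.

Splitting a type does not change its multiplicity. Hence $Y_t(B(P'))$ consists precisely of the pieces of the types in $Y_t(B(P))$ and the halves of the relators in $I_t$. If this layer is nonempty, then by concatenating and regrouping its words we recover $I_t$ and the words of $Y_t(B(P))$. By \eqref{E_random} and (K4),
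\[
K\big(Y_t(B(P))\mid z_k\big)+\theta|I_t|
\le K\big(Y_t(B(P'))\mid z_h\big)+O\big(\#Y_t(B(P'))\log k\big).
\]
If the layer is empty, both sides are zero. Summing over $t$ gives
\begin{equation}\label{E_step1}
\hK(B(P)\mid z_k)+\theta|T|\le\hK(B(P')\mid z_h)+O(\#B(P')\log k).
\end{equation}

\emph{Step 2: cut.} By Lemma~\ref{L_cut}, we can partition $P'$ into patches $P_1,\dots,P_s$ of level $h$ such that
\[
\sum_iE(P_i)\le E(P)+O(k^{-1/2}|P|).
\]
Here we used $\#P'\le|P|$. Moreover, $\sum_ia_0(P_i)\le a_0(P)$, $\sum_i|P_i|=|P|$ and $\sum_i\|P_i\|=\|P'\|$. Summing the induction hypothesis over $i$ gives
\begin{equation}\label{E_step2}
\sum_i\hK(B(P_i)\mid z_h)+\theta\|P'\|
\le E(P)+\lambda a_0(P)+\big(\eps_h+O(k^{-1/2})\big)|P|.
\end{equation}

\emph{Step 3: refold.} The sets $B(P_i)$ partition $B(P')$. By Lemma~\ref{L_refold},
\begin{equation}\label{E_step3}
\hK(B(P')\mid z_h)\le\sum_i\hK(B(P_i)\mid z_h)+O(\#B(P')\log^3k).
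\end{equation}

Combining \eqref{E_blocks}--\eqref{E_step3}, we obtain \eqref{E_main} with
\[
\eps_k=\eps_h+O\big(k^{-1/2}+k^{-1}\log^3k\big)=\eps_h+O(k^{-1/2}).
\]
The levels grow geometrically, so $\eps_k=O(k_0^{-1/2})$ uniformly in $k$.
\end{proof}

\subsection{Proofs of the main results}

Both parts of Theorem~\ref{T_iso} follow by applying Proposition~\ref{P_main} to an entire diagram.

\begin{proof}[Proof of Theorem~\ref{T_iso}]
(a) Let $D$ be a reduced diagram with $N$ inner faces. Choose a level $k$ so large that every inner face is whole and $N\le k^3$. Let $P$ be the set of inner faces. Then $P$ has no blocks, $|P|=\|P\|=\|D\|$, and
\[
E(P)\le\tfrac12\big(\|D\|+|\partial D|\big).
\]
We have $N\le\|D\|/k_0$, and the inner faces have at most $2\|D\|/k_0$ cells of level $k_0$. So $a_0(P)\le5\|D\|/k_0$ by \eqref{E_arcs}. Proposition~\ref{P_main} now gives
\[
\theta\|D\|\le\tfrac12\|D\|+\tfrac12|\partial D|+O(k_0^{-1/2})\|D\|.
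\]
Since $2\theta-1=1-2d$, this proves (a) for large $k_0$. We may also assume that $|\partial D|\ge\eta\|D\|$ for all reduced diagrams.

(b) Let $n\ge k_0$, and let $k$ be the level with $n/\eta\le k<2n/\eta$. Let $w$ be a cyclically reduced word of length $n$ that is trivial in $G$, and let $D$ be a reduced diagram with outer word $w$. Then $\|D\|\le n/\eta\le k$. Hence $D$ has at most $k$ inner faces, and they are all whole at level $k$. The outer face is a single block, of length $n>\eta k/2$.

The set $P$ of all faces is therefore a patch of level $k$. Its only nonempty layer of blocks consists of $w$. We have $|P|=n+\|D\|$ and $E(P)=|P|/2$, and \eqref{E_arcs} gives $a_0(P)\le5|P|/k_0$. By Proposition~\ref{P_main},
\[
K(w\mid z_k)\le\tfrac12n-\eta\|D\|+O(k_0^{-1/2})\big(n+\|D\|\big)\le(\tfrac12+\eps)n,
\]
provided that $k_0$ is large. Here $w$ is regarded as a list with one entry. The level $k$ depends only on $n$, so (K1) shows that there are at most $q^{(1/2+\eps)n}$ such words.

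These conclusions hold with probability at least $1-1/k_0\ge1-\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C_group}]
By (a), there is no reduced spherical diagram. Thus the presentation complex is aspherical and $G$ is torsion-free. Part (a) also applies to diagrams over finite subsets of $R$, so $G$ is a direct limit of hyperbolic groups.

By asphericity, $H_2(G;\Z)$ is the kernel of a homomorphism $\bigoplus_R\Z\to\Z^m$. It has infinite rank if $R$ is infinite, and in that case $G$ is not finitely presentable.

Every nonempty reduced word can be written without cancellation as $uwu^{-1}$, with $w$ cyclically reduced. For a given $w$ there are at most $q^j$ choices of $u$ of length $j$. By (b), the number of trivial reduced words of length $n$ is $O(nq^{(1/2+\eps)n})$. The criterion of Grigorchuk and Cohen \cite{Gri80,Coh82} says that this number has exponential growth rate $q$ when $G$ is amenable. Since $\eps<1/2$, the group $G$ is non-amenable.
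\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_main} for $d<1/2$]
Let $R$ be the set of cyclic reductions of the relators of $G(m,d)$. It presents the same group. The events $\{r\in R\}$ depend on disjoint sets of reduced words, so they are independent. Moreover,
\[
\P(r\in R)\le\sum_{j\ge0}q^j\,q^{(d-1)(|r|+2j)}=\frac{q^{(d-1)|r|}}{1-q^{2d-1}}.
\]
The series converges and each word is a relator with probability less than $1$. Hence $\P(r\in R)<1$ for every $r$.

Fix $d<d'<1/2$ and $0<\eps<1/2-d'$. Choose $k_0$ large enough for Theorem~\ref{T_iso} with parameters $d'$ and $\eps$, and so that $\P(r\in R)\le q^{(d'-1)|r|}$ whenever $|r|>k_0$. With positive probability, $R$ contains no word of length at most $k_0$. Conditioned on this event, $R$ satisfies the hypotheses of Theorem~\ref{T_iso}. With conditional probability at least $1-\eps$, Corollary~\ref{C_group} then shows that $G(m,d)$ is non-amenable, and in particular infinite.
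\end{proof}

\section{The density model near $1/2$}\label{S_half}

For relators of length at most $\ell$, one application of Lemmas~\ref{L_cut} and~\ref{L_copy} suffices. The total cost is $O(\log\ell)$ per face, whatever the multiplicities. Implicit constants in this section depend only on $m$.

\begin{proof}[Proof of Theorem~\ref{T_half}]
Put $\gamma=f\ell$. The group is presented by $M\le q^{\ell/2-\gamma}$ independent, uniformly random reduced words of length $\ell$. Let $R$ be the set of their cyclic reductions.

One such word has a given cyclic reduction $r$ with probability at most $q^{(\ell-|r|)/2-\ell}$. Distinct elements of $R$ come from distinct samples. Hence a given list $I$ of distinct words is contained in $R$ with probability at most $q^{-|I|/2-\gamma\#I}$. By (K1),
\[
\mathbb E\sum_{I\subseteq R}q^{|I|/2+\gamma\#I-K(I)}\le1,
\]
where the sum is over lists of distinct relators and $K$ is taken with the empty condition. So, with probability at least $1-1/\ell$, every such list satisfies
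\begin{equation}\label{E_half}
K(I)\ge\tfrac12|I|+\gamma\#I-\log\ell.
\end{equation}
We assume that this holds.

Let $D$ be a reduced diagram over $R$ with $N$ inner faces. Take a division of size $\ell$ in which each inner face is a single cell, and let $Q$ be the set of these cells. Partition $Q$ into $Q_1,\dots,Q_s$ as in Lemma~\ref{L_cut}. Each layer of $Q_i$ is a list of distinct relators, and at most $\#Q_i$ layers are nonempty. Summing \eqref{E_half} over these layers and applying Lemma~\ref{L_copy}, we find that
\[
\tfrac12|Q_i|+(\gamma-\log\ell)\#Q_i\le\hK(Q_i)\le E(Q_i)+O\big((\#Q_i+a(Q_i))\log\ell\big).
\]
By \eqref{E_arcs}, $\sum_ia(Q_i)\le4N$. By Lemma~\ref{L_cut},
\[
\sum_iE(Q_i)\le\tfrac12\big(\|D\|+|\partial D|\big)+O(N).
\]
Since $\sum_i|Q_i|=\|D\|$, summing over $i$ yields
\[
|\partial D|\ge\big(2\gamma-O(\log\ell)\big)N.
\]

If $\gamma\ge C\log\ell$ for a large enough constant $C$, then $|\partial D|\ge2N$ for every reduced diagram. Thus the group is hyperbolic and torsion-free, and no generator is trivial. It is therefore infinite.
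\end{proof}

\end{document}
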